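\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\QTL}{\mathrm{QTL}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\wait}{\mathrm{wait}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{claimproof}{\noindent\emph{Proof.}\ }{\hfill$\rule{0.35em}{0.35em}$\medskip}

\begin{document}

\title{Physical Team Logic and Quantum Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

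\begin{abstract}
Hyttinen, Paolini and V\"a\"an\"anen proved that quantum team logic is completely axiomatizable and decidable, and asked what happens when only the teams produced by quantum mechanics are admitted. We answer this for each of the four standard models of a Bell experiment by characterizing the affine sections of its set of correlations. Every compact convex set is a section in the approximate and commuting models, and every bounded convex analytic set is a section in the tensor product model. The number of measurements needed depends only on the dimension. It follows that, over a fixed finite set of proposition symbols, validity is complete for $\Pi^0_1$, $\Pi^1_1$, $\Pi^0_3$ or $\Pi^0_2$, according to the model. We also confirm a conjecture of Fu, Miller and Slofstra, and show that the set of tensor product correlations is not Borel.
\end{abstract}

\maketitle

\section{Introduction}

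Hyttinen, Paolini and V\"a\"an\"anen \cite{HPV} designed quantum team logic ($\QTL$) as a probability logic in which the logical Bell inequalities of Abramsky and Hardy \cite{AH} can fail. Building on \cite{FHM}, they proved a Completeness Theorem for it and deduced that it is decidable. Their semantics admits teams that no quantum experiment produces. They asked whether the formulas valid in the physically realizable teams can be axiomatized, and whether they form a recursive set. In this paper we determine exactly which convex sets this physical logic can define, and how complex it is.

There are four standard meanings of ``physically realizable'' for a Bell experiment with $N$ binary measurements per party. They give the sets of probability tables
\[ C_q(N)\subseteq C_{qs}(N)\subseteq C_{qa}(N)\subseteq C_{qc}(N), \]
which come from finite-dimensional tensor products, arbitrary tensor products, limits of these, and commuting operators, respectively.

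When the size of the experiment may vary, undecidability follows from the work of Slofstra \cite{S19,S20} and from $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. Abramsky, Puljuj\"arvi and V\"a\"an\"anen \cite{APV} drew this conclusion for possibilistic teams. The complexity of perfect play in nonlocal games of varying size is known in all four models. It is $\Sigma^0_1$-complete for $q$ \cite{MIP}, $\Pi^0_1$-complete for $qc$ \cite{S20}, $\Pi^0_2$-complete for $qa$ \cite{MNY}, and, by recent work of Douglas and Mghirbi \cite{DM}, $\Sigma^0_2$-complete for $qs$.

Less is known about a fixed experiment. Fu, Miller and Slofstra \cite{FMS} proved that membership of tables with real algebraic entries is $\Pi^0_1$-hard for $qa$ and $qc$, and conjectured that it is $\Pi^0_2$-complete for $qa$. Their theorem does not cover rational tables, which are the tables of finite teams, or the models $q$ and $qs$. On the geometric side, Gao, Ji and Liu \cite{GJL} answered a question of Tsirelson \cite{Ts} by showing that $C_q(4)$, $C_{qa}(4)$ and $C_{qc}(4)$ are not semialgebraic.

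Our main result, Theorem~\ref{main}, says that the affine sections of these sets obey no restriction beyond the evident ones. For each $k$ there is an $N$ such that the $k$-dimensional sections of $C_{qa}(N)$ and of $C_{qc}(N)$ are exactly the compact convex sets, and those of $C_{qs}(N)$ are exactly the bounded convex analytic sets. In particular $C_{qs}(N)$ is not Borel for large $N$. We also characterize the sections with rational coefficients in all four models. This yields Table~\ref{tab} (Theorem~\ref{complexity}), which includes the conjecture of \cite{FMS}. Hence none of the four physical logics has a recursive axiomatization, even with finitely many proposition symbols. For real tables in the commuting model, one infinitary rule restores completeness (Theorem~\ref{compl}).

\begin{table}[h]
$$\begin{array}{|c|c|c|}
\hline
\text{model} & \text{membership of a rational table} & \text{validity of a formula}\\
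\hline
q & \Sigma^0_1 & \Pi^0_1\\
qs & \Sigma^1_1 & \Pi^1_1\\
qa & \Pi^0_2 & \Pi^0_3\\
qc & \Pi^0_1 & \Pi^0_2\\
\hline
\end{array}$$
\caption{Complete classes for every sufficiently large fixed $N$\label{tab}}
\end{table}

The proof has two parts. First we turn a system of operator equations into a table all of whose entries are known in advance. Then we write the runs of a program as such a system. Several ingredients come from earlier work. Perfect agreement yields traces \cite{PSSTW,KPS}, and second moments certify linear relations between projections \cite{MPS}. Our test for a partially entangled qubit uses a vanishing probability in the manner of Hardy \cite{Hardy}. Geometrically decaying Schmidt coefficients are forced in \cite{CS,DM}, and the determinant argument of Claim~\ref{span} is also used in \cite{DM}. Stacks are stored in real numbers as in \cite{SS}, and the use of recurrence to reach $\Sigma^1_1$ goes back to Harel \cite{Harel}. We use $\mathrm{MIP}^*=\mathrm{RE}$ only for the model $qa$.

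\section{Notation}

We write $\omega$ for the set of natural numbers and $\conv(A)$ for the convex hull of $A$. The classes $\Sigma^0_n$, $\Pi^0_n$, $\Sigma^1_1$, $\Pi^1_1$ are lightface \cite{Mos}, and completeness refers to many-one reductions. A polynomial, an affine map or a semialgebraic set is \emph{rational} if it is defined with rational coefficients. A \emph{ball} is an open ball with rational centre and radius. A \emph{basic set} is a subset of $\R^k$ defined by finitely many inequalities $f\geq0$, where $f$ is an integer polynomial. Recall that if a probability measure is concentrated on a Borel subset of a bounded set $A\subseteq\R^k$, then its mean lies in $\conv(A)$.

Let $M$ be a von Neumann algebra with a faithful normal state $\varphi$. An element $a$ has \emph{ratio} $\lambda>0$ if $\varphi(ay)=\lambda\varphi(ya)$ for all $y\in M$. Ratios multiply under products and are inverted by adjoints. A non-zero element has at most one ratio, and $\varphi(a)=0$ if $a$ has a ratio other than $1$. The elements of ratio $1$ form a von Neumann subalgebra on which $\varphi$ is a trace. If $M=B(H)$ and $\varphi=\Tr(\rho\,\cdot)$, then $a$ has ratio $\lambda$ iff $\rho a=\lambda a\rho$.

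A tracial von Neumann algebra is \emph{embeddable} if it has a trace-preserving embedding into a tracial ultraproduct of matrix algebras. This property passes to subalgebras and non-zero corners.

\section{Physical Teams}

A quantum team \cite{HPV} is a finite family of truth assignments, called rows, each defined on a finite set of proposition symbols. If $\chi$ is a propositional formula with symbols in $V$, the term $(\chi;V)$ denotes the proportion of rows satisfying $\chi$ among the rows defined on all of $V$. The formulas of $\QTL$ are the Boolean combinations of rational linear inequalities between such terms.

\begin{definition}[Strategy]
A \emph{strategy} consists of a unit vector $\psi$ in a Hilbert space and projections $(A_i)_{i<N}$, $(B_j)_{j<N}$ with $A_iB_j=B_jA_i$. Writing $\langle A\rangle=\langle A\psi,\psi\rangle$, its \emph{table} is
\[ \big(\langle A_i\rangle,\langle B_j\rangle,\langle A_iB_j\rangle\big)_{i,j<N}\in\R^{N^2+2N}. \]
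The set of all such tables is $C_{qc}(N)$. We get $C_{qs}(N)$ by requiring that the space is $H_A\otimes H_B$, with the $A_i$ acting on $H_A$ and the $B_j$ on $H_B$. We get $C_q(N)$ by requiring also finite dimension. The closure of $C_q(N)$ is $C_{qa}(N)$.
\end{definition}

These sets are convex, they are nested as in the introduction, and $C_{qa}(N)$ and $C_{qc}(N)$ are compact. Mixed states and non-projective measurements give the same sets. From now on $t$ ranges over $\{q,qs,qa,qc\}$. A table determines a joint distribution for each pair of measurements $A_i,B_j$, whose outcomes we represent by proposition symbols $p_i,p_{N+j}$.

\begin{definition}[Physical team]
A quantum team is \emph{$t$-physical} if the domains of its rows are exactly the $N^2$ sets $\{p_i,p_{N+j}\}$, and its distributions on these sets are those of a table in $C_t(N)$. Let $\mathcal L_N$ be the set of formulas in whose terms each $V$ is contained in one of these sets. Let $\Val_t(N)$ be the set of formulas of $\mathcal L_N$ true in all $t$-physical teams.
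\end{definition}

Every rational probability table comes from a team \cite[Section~5]{HPV}. So the tables of $t$-physical teams are exactly the rational points of $C_t(N)$. On these teams, the formulas of $\mathcal L_N$ express exactly the Boolean combinations of rational linear inequalities in the entries of the table.

\begin{definition}[Section]
A set $K\subseteq\R^k$ is a \emph{section} of $C$ if $K=\Lambda^{-1}(C)$ for an injective affine map $\Lambda$. It is a \emph{rational section} if $\Lambda$ can be chosen rational.
\end{definition}

Thus a rational section of $C_t(N)$ is the set of tables satisfying a conjunction of equations of $\mathcal L_N$, described in rational coordinates. Adding zero projections shows that $C_t(N)$ is a rational section of $C_t(N')$ whenever $N\leq N'$.

\begin{definition}
We define four classes of subsets of Euclidean spaces:
\begin{itemize}
\item $\Gamma_q$ consists of the unions of r.e.\ families of rational semialgebraic sets;
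\item $\Gamma_{qs}$ consists of the $\Sigma^1_1$ sets;
\item $\Gamma_{qa}$ consists of the complements of unions of $\Sigma^0_2$ families of balls;
\item $\Gamma_{qc}$ consists of the complements of unions of r.e.\ families of balls.
\end{itemize}
\end{definition}

\begin{lemma}\label{upper}
Every rational section of $C_t(N)$ belongs to $\Gamma_t$.
\end{lemma}

\begin{proof}
The classes are closed under rational affine preimages, so it suffices to consider $C_t(N)$ itself. By Tarski's theorem, the tables realized in a given finite dimension form a rational semialgebraic set, computable from the dimension. This settles $q$. It also shows that the family of rational closed half-spaces containing $C_{qa}(N)$ is $\Pi^0_1$, which settles $qa$. By the convergence of the semidefinite hierarchy of \cite{NPA}, the strict rational linear inequalities valid on $C_{qc}(N)$ are r.e., which settles $qc$. For $qs$ we may take $H_A=H_B=\ell^2$. A strategy is then coded by a sequence of reals, and having a given table is an arithmetical condition on the code.
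\end{proof}

\section{Operator Constraints}

In this section we show that a table can impose polynomial equations on operators while revealing only the expected values that we choose.

\begin{definition}[System]
A \emph{system} consists of variables $y_1,\dots,y_d$, a further variable $S$, and expressions $r_1,\dots,r_m$. Each expression has one of the forms
\begin{equation}\label{forms}
f,\qquad \sum_j f_jSg_j,\qquad S^*S-f,\qquad SS^*-f,
\end{equation}
where $f,f_j,g_j$ are rational non-commutative polynomials in $y_1,\dots,y_d$ and their adjoints.

A \emph{model} is a von Neumann algebra $M$ with a faithful normal state $\varphi$, contractions $y_1,\dots,y_d\in M$ of ratio $1$, and a contraction $S\in M$ of ratio $1/2$. Its \emph{profile} is $\theta=(\varphi(r_i^*r_i))_{i\leq m}$. Every model has \emph{type} $qc$. It has type $qs$ if $M=B(H)$ with $H$ separable, and type $q$ if moreover $\dim H<\infty$. It has type $qa$ if $y_1,\dots,y_d$ generate an embeddable algebra.
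\end{definition}

\begin{theorem}[Realization]\label{real}
For every system there are $N$ and an injective rational affine map $\Lambda:\R^m\to\R^{N^2+2N}$ with the following properties.
\begin{enumerate}[i)]
\item If $t\in\{q,qs\}$ and $\theta$ is the profile of a model of type $t$, then $\Lambda(\theta)\in C_t(N)$.
\item For every $t$, if $\Lambda(\theta)\in C_t(N)$, then $\theta$ is the profile of a model of type $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first attach an \emph{intended strategy} to each model on $B(H)$, with density $\rho$ and profile $\theta$. Its table will be $\Lambda(\theta)$.

\medskip\noindent\textbf{Reduction to unitaries.}
On $\C^2$ let $\delta=\diag(2/3,1/3)$, $v=|1\rangle\langle0|$, $Z_0=v^*v$, $Z_1=vv^*$ and $Z=Z_0-Z_1$. Give $\C^2\otimes H$ the density $\delta\otimes\rho$. Then $v$ has ratio $1/2$, so $T=Sv^*$ has ratio $1$.

A contraction in a finite von Neumann algebra is the mean of two unitaries. So write $T=(x_0+x_0')/2$, with unitaries commuting with $\delta\otimes\rho$. For $1\leq j\leq d$ write $y_j=(x_j+x_j')/2$, with unitaries on $H$ commuting with $\rho$. Let $\mathbb F$ be the free group on the letters $x_j,x_j'$ $(0\leq j\leq d)$ and $Z$. The letters $x_j,x_j'$ with $j\geq1$ are called \emph{marked}.

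Replace each expression $r=r_i$ in \eqref{forms} by the corresponding one of
\[ f,\qquad \sum_j f_jTg_j,\qquad T^*T-fZ_1,\qquad TT^*-fZ_0, \]
and add the expression $T-Z_0TZ_1$. The new expressions $\tilde r$ are elements of the rational group algebra of $\mathbb F$. Their values are
\begin{equation}\label{values}
r,\qquad rv^*,\qquad rZ_1,\qquad rZ_0,\qquad 0,
\end{equation}
so the expected value of $\tilde r^*\tilde r$ is $\theta_i$, $\theta_i/3$, $\theta_i/3$, $2\theta_i/3$ or $0$. Multiply by an even integer and add cancelling pairs of terms, so that each new expression becomes
\[ \tilde r=\sum_{l=1}^n\varepsilon_lg_l\qquad(\varepsilon_l=\pm1,\ g_l\in\mathbb F), \]
where $n=\nu^2$ is a fixed square. Let $\tilde\theta$ denote the expected value of $\tilde r^*\tilde r$. It is a fixed positive rational multiple of $\theta_i$, or $0$ for the added expression.

\medskip\noindent\textbf{A labelled graph.}
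We build a finite graph without loops or multiple edges, with vertex set $I$ and edge labels $\ell(i,j)=\ell(j,i)^{-1}\in\mathbb F$. Start with vertices $o,c$ and an edge $co$ labelled $1$. For each letter $x$ add vertices $a_x,b_x$ and edges $oa_x$, $a_xb_x$, $b_xo$ labelled $1,x,1$. Call these three edges \emph{marked} if $x$ is marked. Write $a=a_Z$ and $b=b_Z$, and mark the edge $oa$ as well.

For each term $\varepsilon_lg_l$ of each $\tilde r$, take the closed walk $o=w_0,\dots,w_h=o$ that spells $g_l$ by going around these triangles. Let $g^{(j)}$ be the product of its first $j$ labels. Add new vertices $k_0,\dots,k_h$, and edges with labels
\[ \ell(c,k_j)=\ell(k_{j-1},k_j)=1,\qquad \ell(k_j,w_j)=g^{(j)},\qquad \ell(k_j,w_{j-1})=g^{(j-1)}. \]
The \emph{faces} are the triangles
\[ \{c,k_0,o\},\quad\{c,k_{j-1},k_j\},\quad\{w_{j-1},k_{j-1},k_j\},\quad\{w_{j-1},w_j,k_j\}\qquad(1\leq j\leq h). \]
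The labels around each face multiply to $1$. Call $k(l)=k_h$ the \emph{end} of the term. Different terms have different, non-adjacent ends.

\medskip\noindent\textbf{The intended strategy.}
Give $\C^I\otimes\C^2\otimes H$ the density $\hat\rho=|I|^{-1}1\otimes\delta\otimes\rho$, with state $\varphi$. For vertices $i$ and edges $ij$ put
\[ e_i=|i\rangle\langle i|,\qquad u_{ij}=|i\rangle\langle j|\otimes\ell(i,j),\qquad X_{ij}=u_{ij}+u_{ji}, \]
where labels are evaluated at the chosen unitaries. For each $\tilde r$ put
\begin{equation}\label{columns}
G=\nu^{-1}\sum_l u_{k(l)c},\qquad G'=\nu^{-1}\sum_l\varepsilon_lu_{k(l)o}.
\end{equation}
Then $G^*G=e_c$, $G'^*G'=e_o$ and $G^*G'=n^{-1}|c\rangle\langle o|\otimes\tilde r$. Hence
\begin{equation}\label{overlap}
\varphi(GG^*G'G'^*)=\tilde\theta/(n^2|I|).
\end{equation}
The following projections commute with $\hat\rho$. We call them \emph{shared}, and both parties measure them.
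\begin{enumerate}[(a)]
\item $e_iZ_s$, for $i\in I$ and $s=0,1$.
\item $E^\pm_{ij}=(e_i+e_j\pm X_{ij})/2$ and $E'_{ij}=(9e_i+16e_j+12X_{ij})/25$, for each edge $ij$.
\item $(e_i+e_j+e_k+X_{ij}+X_{jk}+X_{ik})/3$, for each face $\{i,j,k\}$.
\item $Z_0E^+_{ab}$, $Z_1E^+_{ab}$ and $(e_o+e_a+e_b+X_{oa}+X_{ob}+ZX_{ab})/3$.
\item The positive and negative parts of $G+G^*$ and of $G'+G'^*$, for each $\tilde r$. The first two are $(e_c+GG^*\pm(G+G^*))/2$, and the other two are similar.
\end{enumerate}
Let $\mathcal F$ consist of the $e_i$ and of the $E^+_{ij}$ with $ij$ marked. Its elements commute with $P=(1+v+v^*)/2$. Alice also measures $P$, and $Pf$ and $P(1-f)$ for $f\in\mathcal F$. Bob also measures the projection $Q$ of $\C^2$ onto $(\sqrt{2/3},\sqrt{1/3})$, and enough zero projections to make the two lists equally long.

The Hilbert space consists of the Hilbert--Schmidt operators, with $\psi=\hat\rho^{1/2}$. Alice multiplies on the left and Bob on the right. This is a tensor product strategy, and it is finite-dimensional if $H$ is. The entry for Alice's $A$ and Bob's $B$ is $\Tr(\hat\rho^{1/2}A\hat\rho^{1/2}B)$. It equals $\varphi(AB)$ if $A$ or $B$ commutes with $\hat\rho$.

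\begin{claim}
The table is $\Lambda(\theta)$, for an injective rational affine map $\Lambda$ depending only on the system. The only non-constant entries pair a projection in (e) for $G$ with one for the corresponding $G'$.
\end{claim}

\begin{claimproof}
The diagonal parts of $GG^*$ and $G'G'^*$ both equal $n^{-1}\sum_le_{k(l)}$. Let $Y,Y'$ be their off-diagonal parts. Every shared projection is a fixed rational combination of the operators
\[ e_iZ_s,\qquad X_{ij}\ \ (ij\neq ab),\qquad Z_sX_{ab},\qquad Y,\qquad Y'. \]
For the inner product $\varphi(AB)$, the squared norms of these operators are rational constants, because the labels are unitary. Any two of them occupy disjoint matrix positions or lie under different $Z_s$, except for $Y$ and $Y'$ belonging to the same $\tilde r$. For this pair, \eqref{overlap} gives
\[ \varphi(YY')=\tilde\theta/(n^2|I|)-1/(n|I|). \]
This determines the entries between shared projections and their marginals. It also shows that $\theta$ can be recovered from the table.

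Let $E$ be shared or $1$, and let $f$ be $1$, an element of $\mathcal F$, or the complement of one. Since $v$ has ratio $1/2$,
\[ \varphi(PfE)=\tfrac12\varphi(fE),\qquad\varphi(EQ)=\tfrac23\varphi(EZ_0)+\tfrac13\varphi(EZ_1). \]
These are rational constants. Finally $P\hat\rho^{1/2}Q=P\hat\rho^{1/2}$, so the entry for $Pf$ and $Q$ is $\varphi(Pf)=\varphi(f)/2$.
\end{claimproof}

This proves i). We now prove ii).

\medskip\noindent\textbf{Recovering the operators.}
Take any strategy with table $\Lambda(\theta)$, where $\theta\in\R^m$ is arbitrary. Let $\mathfrak A=B(H_A)\otimes1$ if $t\in\{q,qs\}$. Otherwise let $\mathfrak A$ be the von Neumann algebra generated by Alice's projections. Let $s_\psi\in\mathfrak A$ be the projection onto the closure of $\mathfrak A'\psi$. On $M=s_\psi\mathfrak As_\psi$, the state $\varphi(y)=\langle y\psi,\psi\rangle$ is faithful. A self-adjoint $A\in\mathfrak A$ with $A\psi\in\mathfrak A'\psi$ preserves $\mathfrak A'\psi$, so it commutes with $s_\psi$.

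If $A$ and $B$ are Alice's and Bob's versions of a shared projection, the table gives $\langle A\rangle=\langle B\rangle=\langle AB\rangle$. Hence $A\psi=B\psi$, and $As_\psi$ is a projection in $M$. It has ratio $1$, because for $y\in M$
\[ \varphi(Ay)=\langle y\psi,B\psi\rangle=\langle yB\psi,\psi\rangle=\varphi(yA). \]
We call these projections of $M$ shared too. The inner products $\varphi(EE')$ between them are entries of the table. A linear relation says that a certain squared norm is zero, and $EE'=0$ is equivalent to $\varphi(EE')=0$. By faithfulness we obtain the following principle.

\begin{quote}
$(*)$ Suppose a linear relation between shared projections and $1$, or an orthogonality relation between shared projections, holds in all intended strategies and does not involve the projections for $G$ and $G'$ together. Then it holds in $M$.
\end{quote}

In particular, the projections (a) are mutually orthogonal with sum $1$. Summing them defines $e_i$, $Z_0$, $Z_1$ and $Z=Z_0-Z_1$ in $M$. Put $X_{ij}=E^+_{ij}-E^-_{ij}$ and $u_{ij}=e_iX_{ij}e_j$. To each letter $x$ assign the element $\hat x=u_{oa_x}u_{a_xb_x}u_{b_xo}$ of $M_o=e_oMe_o$. Give $M_o$ the state $\varphi_o=|I|\varphi$.

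\begin{claim}\label{flat}
The $\hat x$ are unitaries of ratio $1$ in $M_o$. Evaluated at them, each $\tilde r$ satisfies $\varphi_o(\tilde r^*\tilde r)=\tilde\theta$. Moreover $\hat Z=u_{oa}Zu_{ao}$.
\end{claim}

\begin{claimproof}
By $(*)$, $X_{ij}^2=e_i+e_j$ and
\[ 2E'_{ij}-e_i-e_j=\big(-7(e_i-e_j)+24X_{ij}\big)/25. \]
The left side has square $e_i+e_j$. Squaring the right side shows that $X_{ij}$ anticommutes with $e_i-e_j$. Therefore $X_{ij}=u_{ij}+u_{ji}$ and $u_{ij}u_{ji}=e_i$, which proves the first assertion.

Let $\Delta$ be the projection (c) of a face. By $(*)$ it is given by the same formula in $M$. The $(i,k)$ entry of $\Delta^2=\Delta$ reads $2u_{ik}+u_{ij}u_{jk}=3u_{ik}$. So $u_{ij}u_{jk}=u_{ik}$ on every face. Along the vertices added for a term, this gives $u_{ck_0}u_{k_0o}=u_{co}$ and
\[ u_{ck_j}u_{k_jw_j}=u_{ck_{j-1}}u_{k_{j-1}w_{j-1}}u_{w_{j-1}w_j}. \]
Hence $u_{ck(l)}u_{k(l)o}=u_{co}g_l$, with $g_l$ evaluated at the $\hat x$.

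Define $G,G'$ by \eqref{columns}. Then $G^*G'=n^{-1}u_{co}\tilde r$. By $(*)$, the two projections in (e) for $G$ are orthogonal and have difference $G+G^*$. Their sum is therefore $(G+G^*)^2=e_c+GG^*$. The same argument applies to $G'$. So the left side of \eqref{overlap} is the same combination of table entries as in an intended strategy, and \eqref{overlap} holds in $M$. That side also equals $n^{-2}\varphi(\tilde r^*\tilde r)$, which proves the second assertion.

The first two projections in (d) have sum $E^+_{ab}$ and lie under $Z_0$ and $Z_1$. So they equal $Z_0E^+_{ab}$ and $Z_1E^+_{ab}$, and $ZX_{ab}$ is the intended linear combination of shared projections. The third projection in (d) now gives $Zu_{ab}=u_{ao}u_{ob}$, just as for a face. Thus $\hat Z=u_{oa}Zu_{ao}$.
\end{claimproof}

\begin{claim}
There is $v\in M$ of ratio $1/2$ with $v^*v=Z_0$ and $vv^*=Z_1$, such that $v$ and $v^*$ commute with every $f\in\mathcal F$.
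\end{claim}

\begin{claimproof}
Let $P,Q$ now denote the projections of the given strategy. The vectors $QZ_0\psi$ and $QZ_1\psi$ are orthogonal, with squared norms $4/9$ and $1/9$ by the table. The table also gives $QP\psi=P\psi$ and $\|P\psi\|^2=1/2$. So the inner products of $P\psi$ with these two vectors are $\langle P\psi,Z_s\psi\rangle=1/3$ and $1/6$. Put $D=\frac34Z_0+\frac32Z_1$. Then
\[ \|P\psi-QD\psi\|^2=\tfrac12-2\big(\tfrac14+\tfrac14\big)+\tfrac14+\tfrac14=0. \]
Since $D\psi\in\mathfrak A'\psi$, the projection $P$ commutes with $s_\psi$, and we replace it by $Ps_\psi\in M$.

Put $R=D^{-1}P=(1+Z/3)P$. Then $R\psi=Q\psi$, and $R^2\psi=QR\psi=R\psi$. By faithfulness $R^2=R$, which says that $PZP=0$. Thus $P$ and $ZPZ$ are orthogonal projections, each of expected value $1/2$, and so their sum is $1$. In other words, $2P-1$ anticommutes with $Z$. Put $v=2Z_1PZ_0$. Then $v^*v=Z_0$, $vv^*=Z_1$ and $2P-1=v+v^*$.

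For $y\in M$ we have
\[ \varphi(yR)=\langle yQ\psi,\psi\rangle=\langle y\psi,Q\psi\rangle=\varphi(R^*y). \]
Replacing $y$ by $Z_0yZ_1$ gives $\frac23\varphi(yv)=\frac43\varphi(vy)$. So $v$ has ratio $1/2$.

Fix $f\in\mathcal F$. Let $P_1,P_2\in M$ be the compressions of Alice's measurements intended as $Pf$ and $P(1-f)$. They are positive contractions. By the table, neither of these measurements occurs together with $1-Q$. Hence $P_j\psi=P_jR\psi$, so $P_j=P_jR$, and consequently $P_j=P_jP$. The table also gives $\varphi(P_1(1-f))=\varphi(P_2f)=0$. As $f$ has ratio $1$, it follows that $P_1\leq f$ and $P_2\leq1-f$. So $P_1+P_2$ is a positive contraction supported under $P$. It has the same expected value as $P$, and therefore equals $P$. Thus $f$ commutes with $P$, that is,
\[ fv-vf=v^*f-fv^*. \]
The two sides have ratios $1/2$ and $2$, so both vanish.
\end{claimproof}

It follows that $v$ and $v^*$ commute with the $e_i$ and with the $u_{ij}$ on marked edges. We cut $v$, $Z_0$, $Z_1$ and $Z$ down to $M_o$. There $v$ and $v^*$ commute with $\hat x$ for each marked letter $x$. Also $\hat Z=Z$, since the edge $oa$ is marked.

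Put $y_j=(\hat x_j+\hat x_j')/2$ and $T=(\hat x_0+\hat x_0')/2$. The added expression vanishes by Claim~\ref{flat}, so $T=Z_0TZ_1$. Then $S=Tv+vT$ is a contraction of ratio $1/2$. It commutes with $v$ and $v^*$, and $T=Sv^*$. So the new expressions, before scaling, again have the values \eqref{values}. If $y$ commutes with $v$ and $v^*$, then $\varphi_o(yZ_1)=\varphi_o(vyv^*)=\frac12\varphi_o(yZ_0)$, whence $\varphi_o(yZ_1)=\frac13\varphi_o(y)$. Claim~\ref{flat} therefore shows that we have a model in $M_o$ with profile $\theta$.

\medskip\noindent\textbf{The type.}
If $t\in\{q,qs\}$, then $M_o$ is the algebra of all bounded operators on a subspace of the support of Alice's density. So the model has type $t$. For $qc$ there is nothing to prove.

Let $t=qa$, and let $\mathcal A$ be the universal unital $C^*$-algebra generated by $N$ projections. Finite-dimensional strategies whose tables converge to $\Lambda(\theta)$ give states on $\mathcal A\otimes_{\min}\mathcal A$. Let $\Omega$ be a weak$^*$ cluster point, and use its GNS strategy in the argument above. Let $\mathcal A_0$ be the subalgebra generated by the shared projections, and let $\tau$ be the trace induced on it by $\varphi$. Since $A\psi=B\psi$ for shared projections, $\Omega(w\otimes w')=\tau(ww'^{\,\mathrm{rev}})$ for words $w,w'$, where $\mathrm{rev}$ denotes reversal. So the functional $y\otimes y'^{\,\mathrm{op}}\mapsto\tau(yy')$ is continuous on $\mathcal A_0\otimes_{\min}\mathcal A_0^{\mathrm{op}}$.

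By \cite[Theorem~6.2.7]{BO}, such a trace is a limit of normalized matrix traces along unital completely positive maps that are asymptotically multiplicative in the $2$-norm. Hence the shared projections generate an embeddable algebra. The $y_j$ lie in a corner of it, so the model has type $qa$.
\end{proof}

\section{Programs}

We now let $S$ carry a computation forward. Since $S$ has ratio $1/2$, an infinite computation will have finite total weight.

\begin{definition}[Program]
A \emph{program} with $d$ registers is a finite list of instructions. Instruction $i$ has a \emph{guard} $K_i\subseteq[-1,1]^d$, which is a basic set, and a rational polynomial map $F_i:\R^d\to\R^d$. It is declared to be \emph{ordinary}, \emph{waiting} or \emph{halting}. The guards are pairwise disjoint, instruction $0$ is ordinary, and no $F_i(K_i)$ meets $K_0$.

The \emph{run} from $x^0\in K_0$ is given by $x^{n+1}=F_i(x^n)$ if $x^n\in K_i$ and $i$ is not halting. It \emph{halts} on reaching the guard of a halting instruction, and it \emph{gets stuck} on reaching a point outside all guards. The \emph{weight} of step $0$ is $w_0=1$. We put $w_{n+1}=w_n/2$ after an ordinary step and $w_{n+1}=w_n$ after a waiting step.
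\end{definition}

Programs can simulate Turing machines. One register holds the control state as one of finitely many rational numbers, and two others hold stacks. The binary word $b_1b_2\ldots$ is stored as $\sum_j(2b_j+1)4^{-j}$. Pushing and popping are then affine. The disjoint sets $\{0\}$, $[1/4,1/2]$ and $[3/4,1]$ detect an empty stack, top bit $0$ and top bit $1$.

In our programs, the first $k$ registers hold an \emph{input} $z\in[0,1]^k$ that never changes. A further stack, with arbitrary initial value in $[0,1]$, supplies \emph{guesses}. Every infinite sequence of bits can be supplied in this way, and the run gets stuck if a required bit cannot be read. The guard $K_0$ fixes all the other registers.

The simulated machine can \emph{assert} that $z$ lies in any basic set that it has computed. To assert $f(z)\geq0$, write $f$ as a sum of at most $2^L$ monomials with coefficients $\pm1$. Form each monomial in a register by starting from $1$, halving $L$ times and multiplying by coordinates of $z$. Add the results, with their signs, in another register. Then pass through an instruction whose guard requires this register to be non-negative. All values stay in $[-1,1]$, and the run gets stuck exactly if the assertion is false.

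For the model $qa$ we need the following form of $\mathrm{MIP}^*=\mathrm{RE}$. A \emph{game} is a set $\{1,\dots,l\}$ partitioned into questions, together with a set of forbidden pairs that includes all pairs of distinct elements of one question. A \emph{solution} in a non-zero algebra is a family of projections $P_1,\dots,P_l$ such that $P_iP_j=0$ for forbidden pairs and the projections of each question sum to $1$.

\begin{fact}[\cite{MIP}; see also \cite{KPS,MNY}]\label{mip}
From a Turing machine one can compute a game with the following properties. If the machine halts, the game has a solution in a matrix algebra. If it does not halt, the game has no solution in an embeddable algebra.
\end{fact}

We check games with a fixed number of operators. Let $u$ be a unitary, let $p,e$ be projections, and put $p^{(i)}=u^{-i}pu^i$. The \emph{words} of a game are the following products of the \emph{letters} $u,u^*,p,1-p,e,1-e$:
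\[ \prod_{i=1}^lu^{-i}(1-e)u^i,\qquad ep^{(i)}(1-e),\qquad ep^{(i)}p^{(j)},\qquad e\prod_{i\in\mathcal Q}(1-p^{(i)}). \]
Here $(i,j)$ ranges over forbidden pairs and $\mathcal Q$ over questions. If all the words vanish in a non-zero algebra, then $e\neq0$ and the $ep^{(i)}$ form a solution in the corner of $e$. Conversely, a solution on $\C^D$ makes all the words vanish on $\C^l\otimes\C^D$: let $u$ be the cyclic shift, $p=\diag(P_1,\dots,P_l)$, and $e$ the projection onto the last block.

An ordinary instruction may carry one of the tags \emph{renew}, \emph{reset}, \emph{append a letter}, or \emph{check}. Tags have no effect on the run. To \emph{test} a Turing machine, the program computes its game and executes a renew instruction. Then, for each word, it resets, appends the letters of the word in order, and checks. Untagged instructions may occur in between, and tags are used in no other way.

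\begin{definition}[Successful run]
A run is \emph{$q$-successful} if it halts, and \emph{$qc$-successful} if it is infinite. It is \emph{$qa$-successful} if it is infinite and every machine that it tests halts. It is \emph{$qs$-successful} if it is infinite and its waiting steps have total weight $1$.
\end{definition}

\begin{lemma}\label{prog}
Let $A\subseteq[0,1]^k$ belong to $\Gamma_t$. There is a program for which $A$ is the set of inputs of $t$-successful runs. It has halting instructions only if $t=q$, and tags only if $t=qa$. It has a waiting instruction only if $t=qs$, and then:
\begin{enumerate}[i)]
\item the waiting steps of any run have total weight at most $1$;
\item the waiting instruction requires a pair of registers $\zeta\in\C$ to satisfy $|\zeta|=1$, and multiplies $\zeta$ by $(3+4\sqrt{-1})/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\mathcal B_n)_{n\in\omega}$ be an effective list of the basic subsets of $\R^k$.

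\smallskip\noindent\textit{Case $q$.} The inequality $f>0$ is the disjunction of the inequalities $mf-1\geq0$ for $m\geq1$. So $A=\bigcup_{n\in J}\mathcal B_n$ with $J$ r.e. The program guesses $n$ in unary, searches for $n$ in $J$, asserts $z\in\mathcal B_n$, and halts.

\smallskip\noindent\textit{Case $qc$.} Here $A=\bigcap_{n\in J}\mathcal B_n$ with $J$ r.e. The program runs forever, enumerating $J$ and asserting $z\in\mathcal B_n$ for each $n$ found.

\smallskip\noindent\textit{Case $qa$.} Here $A=\bigcap_{n\in J}\mathcal B_n$ with $J\in\Sigma^0_2$. There is a computable family of Turing machines such that $n\notin J$ iff $\mathsf M_{n,j}$ halts for all $j$. In round $n$ the program guesses a bit. Accordingly, it either asserts $z\in\mathcal B_n$ or puts $n$ on a list. It then tests $\mathsf M_{n',j}$ for all listed $n'$ and all $j\leq n$. Some choice of guesses is successful iff, for every $n$, either $z\in\mathcal B_n$ or $n\notin J$.

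\smallskip\noindent\textit{Case $qs$.} The set $A$ is the projection of an effectively closed subset of $\R^k\times\omega^\omega$. Hence, for some computable function $\beta$,
\[ A=\bigcup_{\gamma\in\omega^\omega}\bigcap_{m\geq1}\mathcal B_{\beta(\gamma\restriction m)}. \]
Use extra registers $h,b,c,\zeta$, all initially $1$. Every ordinary instruction halves $h$, so that $h$ is always the current weight. In round $m$ the program guesses $\gamma(m-1)$ in unary, asserts $z\in\mathcal B_{\beta(\gamma\restriction m)}$, halves $b$, and enters a loop. If the next guess is $0$, an ordinary instruction pops it and begins the next round. If the next guess is $1$, the waiting instruction applies. Its guard also requires $c-h\geq b$ and $|\zeta|=1$. It pops the guess, replaces $c$ by $c-h$, rotates $\zeta$ as in ii), and stays in the loop.

The waiting weight accumulated so far is always $1-c\leq1-b$. This gives i). It also shows that a successful run completes infinitely many rounds, so that $z\in A$. Conversely, let $z\in A$ and guess a witness $\gamma$. On entering the loop, $c$ and $b$ are integer multiples of $h$, with $c\geq b$. So we can wait until $c=b$ in every round. Then $c\to0$, and the run is successful.
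\end{proof}

\begin{lemma}\label{hull}
If $A\subseteq[0,1]^k$ belongs to $\Gamma_t$, then $\conv(A)$ is a rational section of $C_t(N)$ for some $N$.
\end{lemma}

\begin{proof}
Take the program of Lemma~\ref{prog}. We form a system with variables $x_1,\dots,x_d$ for the registers, $\pi_i$ for the instructions, $W$, $S$, and some auxiliary variables. Write $\pi$, $\pi_\ord$ and $\pi_\wait$ for the sums of $\pi_i$ over all, ordinary and waiting instructions. Consider the following equations.
\begin{enumerate}[(1)]
\item The $x_j$ are self-adjoint and commute. The $\pi_i$ are mutually orthogonal projections commuting with the $x_j$.
\item For each inequality $f\geq0$ defining $K_i$, scaled so that $|f|\leq1$ on $[-1,1]^d$, we have $\pi_if(x)=y^*y$ with a new variable $y$. For $j\leq k$ we have $\pi_0x_j=\eta_j^*\eta_j$ with a new variable $\eta_j$.
\item $S^*S=\pi_\ord$, $W^*W=\pi_\wait$, and $SS^*=\pi-\pi_0-WW^*$.
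\item $x_jS\pi_i=S\pi_iF_i(x)_j$ for ordinary $i$, and $x_jW\pi_i=W\pi_iF_i(x)_j$ for waiting $i$.
\end{enumerate}
If $t=qa$, add variables $u,p,e,g$ commuting with the $x_j$ and $\pi_i$, and the following equations.
\begin{enumerate}[(1)]\setcounter{enumi}{4}
\item $u^*u=uu^*=\pi$, and $p,e$ are projections under $\pi$. Unless $i$ is tagged renew, $yS\pi_i=S\pi_iy$ for $y=u,p,e$.
\item $gS\pi_i$ equals $S\pi_i$ if $i$ resets, $S\pi_igy$ if $i$ appends the letter $y$, and $S\pi_ig$ otherwise. If $i$ checks, then $g\pi_i=0$.
\end{enumerate}
The expressions of the system are the differences of the two sides of these equations, followed by $\pi_0,\pi_\wait,\eta_1,\dots,\eta_k$. Let $\epsilon=1$ if $t=qs$, and $\epsilon=0$ otherwise. For $z\in\R^k$ put
\[ \theta(z)=(0,\dots,0,\ 1/3,\ \epsilon/3,\ z_1/3,\dots,z_k/3). \]
With $N$ and $\Lambda$ from Theorem~\ref{real}, we show that $\Lambda(\theta(z))\in C_t(N)$ iff $z\in\conv(A)$.

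\medskip\noindent\textbf{From runs to tables.}
By convexity we may assume that $z\in A$. Take a successful run with input $z$. Its non-waiting steps have total weight at most $2$, so $\sum_nw_n\leq3$. Let $H$ have a basis vector $\xi_n$ for each step, with $\rho\xi_n=(w_n/3)\xi_n$. If $\sum_nw_n<3$, add a basis vector carrying the remaining weight, on which all variables vanish.

Let $x$ act on $\xi_n$ as $x^n$, and let $\pi_i$ project onto the steps that use instruction $i$. Let $S$ and $W$ send $\xi_n$ to $\xi_{n+1}$ at ordinary and waiting steps respectively, and to $0$ at other steps. Take square roots for the variables in (2). For $t\neq qa$ this is a model of type $qs$ with profile $\theta(z)$, and it has type $q$ if $t=q$. So Theorem~\ref{real} i) applies.

For $t=qa$, fix $J\in\omega$. The games of the first $J$ tests have matrix solutions. So there are matrices $u,p,e$ for each of these tests, all on a common space $\C^D$, that make its words vanish. Tensor the model with $\C^D$, carrying its normalized trace. Use the matrices of the $j$-th test, $j\leq J$, from the step after its renew instruction up to and including the next renew instruction. At all other steps let $u=1$ and $p=e=0$. Define $g$ step by step using (6), starting from $0$.

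The only equations that can fail are the equations $g\pi_i=0$, and only at steps of later tests. The total weight of these steps tends to $0$ as $J\to\infty$. So the profiles tend to $\theta(z)$. Their tables lie in $C_{qs}(N)$, and hence $\Lambda(\theta(z))\in C_{qa}(N)$.

\medskip\noindent\textbf{From tables to runs.}
Suppose $\Lambda(\theta(z))\in C_t(N)$. Theorem~\ref{real} ii) gives a model of type $t$ with profile $\theta(z)$. By faithfulness all the equations hold in it.

Let $\sigma$ be the joint spectrum of $x$ on the range of $\pi$, and let $E(\cdot)$ be its spectral measure there. By (1), (2) and the disjointness of the guards, $\sigma\subseteq\bigcup_iK_i$ and $\pi_i=E(K_i)$. By (3), the projections $\pi_0$, $SS^*$ and $WW^*$ have sum $\pi$, so they are orthogonal. Thus $U=S+W$ is a partial isometry from $\pi_\ord+\pi_\wait$ onto $\pi-\pi_0$.

For non-halting $i$, equation (4) says that $U\pi_i$ intertwines $F_i(x)$ with $x$. So $F_i(\sigma\cap K_i)\subseteq\sigma$, and no run starting in $\sigma$ gets stuck. The measure $\mu=3\varphi(\pi_0E(\cdot))$ is a probability measure on $\sigma\cap K_0$, under which the mean of the input is $z$. It suffices to show that $\mu$ is concentrated on a closed or countable set of points with successful runs. The inputs of those points form a Borel subset of $A$, and so $z\in\conv(A)$.

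\smallskip\noindent\textit{Case $qc$.} Every run from $\sigma\cap K_0$ is infinite.

\smallskip\noindent\textit{Case $q$.} Each point of $\sigma\cap K_0$ has a joint eigenvector $\xi$ in the range of $\pi$. If its run were infinite, then $S^n\xi\neq0$ for all $n$. But $S$ halves the eigenvalues of the invertible matrix $\rho$, so $S$ is nilpotent.

\smallskip\noindent\textit{Case $qa$.} Consider a test in a run from $\sigma\cap K_0$. Let $i_0,\dots,i_n$ be its instructions after renew, up to the last check. Let $O$ be the set of points of $\sigma$ from which the program executes exactly these instructions next. The guards are disjoint and compact, so $O$ is open in $\sigma$. It is also non-empty. Hence $E=E(O)$ is non-zero, and it commutes with $u,p,e,g$.

By (4), for $j\leq n$ the operator $S^jE$ is a partial isometry with initial projection $E$ and range under $\pi_{i_j}$. By (5), $yS^jE=S^jEy$ for every letter $y$. By (6) and induction, after the first reset we have $gS^jE=S^jEw$, where $w$ is the product of the letters appended since the last reset. At a check this gives $Ew=0$. So all the words of the game vanish in the corner of $E$, and the game has a solution in an embeddable algebra. By Fact~\ref{mip} the tested machine halts. Thus every run from $\sigma\cap K_0$ is successful.

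\smallskip\noindent\textit{Case $qs$.} The density $\rho$ is compact and injective, and it commutes with $x$ and $\pi_0$. So the range of $\pi_0$ has an orthonormal basis $\Xi$ of joint eigenvectors of $\rho$ and $x$. The measure $\mu$ is concentrated on their eigenvalues for $x$. Since $U$ is an isometry from $\pi$ onto $\pi-\pi_0$, the vectors $U^n\xi$, for $n\in\omega$ and $\xi\in\Xi$, are orthonormal. If $(x^n)$ is the run from the eigenvalue of $\xi$, then $U^n\xi$ has eigenvalue $x^n$ for $x$ and eigenvalue $w_n\langle\rho\xi,\xi\rangle$ for $\rho$.

\begin{claim}\label{span}
The vectors $U^n\xi$ span the range of $\pi$.
\end{claim}

\begin{claimproof}
Their closed span reduces $\rho$, $x$, the $\pi_i$ and $U$, and hence also $S$ and $W$. Suppose that its orthogonal complement in the range of $\pi$ is non-zero. Let $\mathcal G$ be the eigenspace of the largest eigenvalue of $\rho$ on this complement. It is finite-dimensional.

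Since $S^*$ doubles eigenvalues, $S^*\mathcal G=0$. Also $\pi_0\mathcal G=0$, so $WW^*=1$ on $\mathcal G$ by (3). As $W^*$ preserves $\mathcal G$, the restriction of $W$ to $\mathcal G$ is unitary, and $\mathcal G$ lies in the range of $\pi_\wait$. By Lemma~\ref{prog} ii), $\zeta$ is unitary on $\mathcal G$, and $\zeta W=\lambda W\zeta$ there, where $\lambda=(3+4\sqrt{-1})/5$. Taking determinants gives $\lambda^{\dim\mathcal G}=1$. This is impossible, since $\lambda$ is not an algebraic integer.
\end{claimproof}

Let $\kappa(\xi)\leq1$ be the total waiting weight of the run belonging to $\xi$. By the claim,
\[ \sum_{\xi\in\Xi}\langle\rho\xi,\xi\rangle\,\kappa(\xi)=\varphi(\pi_\wait)=\tfrac13=\varphi(\pi_0)=\sum_{\xi\in\Xi}\langle\rho\xi,\xi\rangle. \]
Hence $\kappa(\xi)=1$ for every $\xi$, and all these runs are successful.
\end{proof}

\section{Physical Team Logic}

We can now characterize the definable sets.

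\begin{theorem}[Definability]\label{main}
For every $k$ there is an $N$ such that the following hold for every bounded convex set $K\subseteq\R^k$.
\begin{enumerate}[i)]
\item For each $t$, the set $K$ is a rational section of $C_t(N)$ iff $K\in\Gamma_t$.
\item For $t\in\{qa,qc\}$, the set $K$ is a section of $C_t(N)$ iff $K$ is compact.
\item The set $K$ is a section of $C_{qs}(N)$ iff $K$ is analytic.
\end{enumerate}
\end{theorem}

\begin{proof}
Necessity follows from Lemma~\ref{upper}. For sufficiency we may rescale so that $K\subseteq[0,1]^k$.

In each case there is a single set $\mathcal U\subseteq[0,1]\times[0,1]^k$ in $\Gamma_t$ that has all the relevant sets $K$ among its fibres $\mathcal U_a$. For i), let the fibre over $2^{-n}$ be the $n$-th set in an effective list of the subsets of $[0,1]^k$ in $\Gamma_t$. Let the fibre over $0$ be the whole cube, and let the other fibres be empty. For ii) and iii), use the standard effectively closed set universal for closed sets, and the standard $\Sigma^1_1$ set universal for analytic sets, with parameters in the Cantor set \cite{Mos}.

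The set $A=\{(a,a^2,z):(a,z)\in\mathcal U\}$ is in $\Gamma_t$. By Lemma~\ref{hull}, $\conv(A)$ is a rational section of some $C_t(N)$. By strict convexity of the parabola,
\[ \{z:(a,a^2,z)\in\conv(A)\}=\conv(\mathcal U_a). \]
So if $K=\mathcal U_a$, then $K$ is a section of $C_t(N)$, and it is a rational section if $a$ is rational. Take the largest of the finitely many values of $N$ obtained.
\end{proof}

\begin{corollary}
For all sufficiently large $N$, the set $C_{qs}(N)$ is not Borel.
\end{corollary}

\begin{proof}
Let $A\subseteq[0,1]$ be analytic but not Borel. The convex hull of $\{(a,a^2):a\in A\}$ is analytic, and it meets the parabola in a copy of $A$. So it is not Borel. It is a section of $C_{qs}(N)$, and sections of Borel sets are Borel.
\end{proof}

We come to the question of \cite{HPV}.

\begin{theorem}[Complexity]\label{complexity}
There is an $N_0$ such that, for each fixed $N\geq N_0$ and each $t$, the set of rational points of $C_t(N)$ and the set $\Val_t(N)$ are complete for the classes in Table~\ref{tab}. In particular, $\Val_t(N)$ is not recursively axiomatizable.
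\end{theorem}

\begin{proof}
Let $\mathcal C$ be $\Sigma^0_1$, $\Sigma^1_1$, $\Pi^0_2$ or $\Pi^0_1$ for $t=q,qs,qa,qc$, respectively. Let $\exists\mathcal C$ be the class obtained by adding an existential number quantifier. It is $\Sigma^0_1$, $\Sigma^1_1$, $\Sigma^0_3$ or $\Sigma^0_2$. By Lemma~\ref{upper}, the set of rational points of $C_t(N)$ is in $\mathcal C$. A formula is outside $\Val_t(N)$ iff one of these points falsifies it. So the complement of $\Val_t(N)$ is in $\exists\mathcal C$.

For hardness, choose $R\subseteq\omega^2$ in $\mathcal C$ such that $\{n:R(n,0)\}$ is $\mathcal C$-complete and $\{n:\exists m\,R(n,m)\}$ is $\exists\mathcal C$-complete. One can use even $n$ for the first requirement and odd $n$ for the second. Put
\[ A=\{(2^{-n},4^{-n},2^{-m}):R(n,m)\}\cup\{(a,a^2,s)\in[0,1]^3:as=0\}. \]
Then $A\in\Gamma_t$. This is immediate for $q$ and $qs$. For $qa$ and $qc$, start from the effectively closed set obtained when $R=\omega^2$, and remove a small ball around each isolated point for which $R(n,m)$ fails.

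By Lemma~\ref{hull}, for every large $N$ we have $\conv(A)=\Lambda^{-1}(C_t(N))$, with $\Lambda$ injective, rational and affine. Any convex combination of points of $A$ equal to $(2^{-n},4^{-n},s)$ uses only points with first coordinate $2^{-n}$. Therefore $\Lambda(2^{-n},4^{-n},1)\in C_t(N)$ iff $R(n,0)$. This proves hardness of membership.

From $n$ we can compute a formula $\alpha_n\in\mathcal L_N$ saying that the table lies on the ray
\[ \{\Lambda(2^{-n},4^{-n},s):s>0\}. \]
If any point of $C_t(N)$ satisfies $\alpha_n$, then $R(n,m)$ holds for some $m$. Conversely, if $R(n,m)$ holds, then $s=2^{-m}$ gives a rational point of $C_t(N)$, and so a $t$-physical team satisfying $\alpha_n$. Thus $\neg\alpha_n\in\Val_t(N)$ iff there is no $m$ with $R(n,m)$.
\end{proof}

\begin{remark}
Perfect play in the model $qs$ is only $\Sigma^0_2$-complete \cite{DM}, whereas membership is $\Sigma^1_1$-complete. Perfect play asks that certain probabilities vanish. Our tables also prescribe the non-zero value $\varphi(\pi_\wait)=1/3$. This value can be lost in a limit of runs in which waiting is postponed for longer and longer.
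\end{remark}

Although no recursive calculus is complete, a standard compactness argument gives a complete infinitary one for $qc$, provided that real tables are admitted. Consider the calculus for $\mathcal L_N$ with the following axioms:
\begin{itemize}
\item the valid formulas of $\QTL$, which are axiomatized in \cite{HPV};
\item the no-signalling equations $(p_i;\{p_i\})=(p_i;\{p_i,p_j\})$, for each pair $\{p_i,p_j\}$ measured together;
\item the strict rational linear inequalities valid on $C_{qc}(N)$.
\end{itemize}
This set of axioms is r.e. The rules are modus ponens and the following Archimedean rule, in which $\ell$ is a rational affine combination of terms:
\begin{center}
from $\beta\rightarrow\ell<1/n$ for all $n\geq1$, infer $\beta\rightarrow\ell\leq0$.
\end{center}

\begin{theorem}[Completeness]\label{compl}
A formula of $\mathcal L_N$ is provable in this calculus iff it is true at every point of $C_{qc}(N)$. For $N\geq N_0$, no recursive finitary calculus has the same theorems.
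\end{theorem}

\begin{proof}
If a formula fails at a no-signalling table, then it fails at a rational one, and hence in a team. So the first group of axioms is sound. The other axioms and the rules are clearly sound. Also, the first two groups of axioms prove every formula that is true at all no-signalling tables.

Suppose that $\alpha$ is true throughout $C_{qc}(N)$. Write $\neg\alpha$ as a disjunction of formulas $\beta\wedge\bigwedge_{j<m}\ell_j>0$, where $\beta$ is a conjunction of weak inequalities. For any $n_0,\dots,n_{m-1}\geq1$, the formula $\beta\wedge\bigwedge_{j<m}\ell_j\geq1/n_j$ defines a compact convex set of no-signalling tables disjoint from $C_{qc}(N)$. An axiom of the third group separates the two sets, so this formula is refutable. Applying the Archimedean rule to each $j$ in turn refutes $\beta\wedge\bigwedge_{j<m}\ell_j>0$. Hence $\alpha$ is provable.

The formulas $\neg\alpha_n$ in the proof of Theorem~\ref{complexity} show that the set of theorems is $\Pi^0_2$-hard. So it is not r.e.
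\end{proof}

\begin{remark}
We have not tried to make $N_0$ small, and our construction gives a very large value. The sets $C_t(2)$ are semialgebraic, while \cite{GJL} finds sections that are not semialgebraic already for $N=4$.
\begin{quote}
\textbf{Open Question:} What is the least $N$ for which $\Val_t(N)$ is undecidable?
\end{quote}
\end{remark}

\section{Conclusion}

Quantum team logic is decidable when all quantum teams are admitted. On physical teams, its equations define every bounded convex set in the class $\Gamma_t$, using a number of proposition symbols that depends only on the dimension. This determines the complexity of validity in each of the four models of a Bell experiment and rules out a recursive axiomatization in all of them. In the tensor product model, validity is not even arithmetical.

\end{document}
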